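\documentclass[12pt,a4paper]{article}
\usepackage{times,amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Deciding $\forall\exists$-sentences over free groups\\ in exponential space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the $\forall\exists$-theory of a non-abelian free group, with constants, is decidable in exponential space. Its decidability is part of the solution of Tarski's problem by Kharlampovich and Myasnikov, but no complexity bound seems to have been known. Our proof is independent of that solution and uses only combinatorics on words. By Stallings folds we turn any counterexample to a sentence into one which has a short description on every scale, and we search for such counterexamples by recompression. We also observe that the full first-order theory is not elementary recursive.
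\end{abstract}

\section{Introduction}\label{sec:intro}

This paper gives an algorithm, with an explicit complexity bound, for sentences
\[
 \forall y_1\cdots\forall y_d\ \exists x_1\cdots\exists x_k\ \phi(x,y)
\]
over a non-abelian free group. Here $\phi$ is an arbitrary Boolean combination of equations with constants.

Tarski asked whether the first-order theory of a free group is decidable. Makanin \cite{Mak82,Mak84} proved this for the existential theory and, using work of Merzlyakov \cite{Mer66}, for the positive theory. The existential theory was later placed in PSPACE \cite{DGH05}. Sentences of type $\forall\exists$ with inequations are the next case, and they occupy a central position, since every formula is equivalent to a Boolean combination of $\forall\exists$-formulas \cite{SelaV,KM06}. Sela devoted the paper \cite{SelaIV} to an iterative procedure for validating them. Kharlampovich and Myasnikov \cite{KM06} proved that the $\forall\exists$-theory, and the whole theory, is decidable; see \cite{KM13} for torsion-free hyperbolic groups. These proofs rest on the structure theory of fully residually free groups. We know of no complexity bound for the $\forall\exists$-theory in the literature, not even a primitive recursive one.

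One way to make that structure theory accessible to algorithms is to represent group elements by infinite, non-Archimedean words. This was done for Lyndon's group $F^{\Z[t]}$ by Myasnikov, Remeslennikov, and Serbin \cite{MRS05}, and over an arbitrary base group by Diekert and Myasnikov \cite{DM}. In \cite{DM} the Word Problem is solved by splitting finitely many infinite words along their overlaps and periods and then treating one degree at a time. The present paper starts from the question whether this kind of combinatorics can reach Tarski's problem directly. We work with very long finite words, and the levels of a parsing take the place of the degrees.

Our first main result, Theorem~\ref{thm:narrow}, says that a false sentence has a \emph{narrow} counterexample $y$, in a free group with at most $d$ additional generators. Narrow means that all factors of $y$ can be seen at exponentially many marked places. There is no restriction on the length of $y$ at this point. For the proof we begin with any counterexample and regard its $d$ components as new generators. If the resulting tuple has a witness $x$, then one of the inequations must fail for the original values. This is a relation between the new generators, and we fold along it. The rank drops, so there are at most $d$ rounds. The idea of passing to the place where the inequations of a formal witness fail is that of \cite{SelaIV,KM06}, where termination is a major difficulty. Here termination is immediate, and the work lies in keeping the tuple narrow.

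Our second main result, Theorem~\ref{thm:main}, is that \emph{the $\forall\exists$-theory is in} EXPSPACE, and that a false sentence has a counterexample of at most triply exponential length. When a narrow tuple is parsed again and again, its alphabet stays of exponential size. On each level it is then enough to remember which small systems of word equations are solvable over the tuple.

In the last section we derive from known results that the full theory is not elementary recursive (Theorem~\ref{thm:lower}). Thus no bound like ours holds for all sentences. We do not determine the exact complexity of the $\forall\exists$-theory, and we give no upper bound for the full theory.

The parsing technique is a variant of Je\.z's recompression \cite{Jez16,DJP16}. Cutting at local minima, and its effect on the alphabet, come from the theory of locally consistent parsing \cite{MSU97,CEKNP}. Narrowness is a version of the string attractors of Kempa and Prezza \cite{KP18}, and Lemma~\ref{lem:shortest} adapts an observation of Plandowski and Rytter \cite{PR98}. Apart from textbook facts and Stallings folds \cite{Sta83}, the upper bound uses two results without proof: the PSPACE algorithm of \cite{DGH05} and the standard bound for solutions of integer programs \cite{GS78}. JSJ decompositions, Makanin--Razborov diagrams, and actions on $\Lambda$-trees are not needed.

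\section{Preliminaries on word equations}\label{sec:pre}

Throughout, $A$ is a finite set with $\abs A\geq 2$, and $F(A)$ is the free group with basis $A$. We fix a sentence
\[
 \Phi=\forall y\,\exists x\ \phi(x,y),\qquad y=(y_1,\dots,y_d).
\]
The formula $\phi$ is a Boolean combination of \emph{atoms} $r=1$, where $r$ is a word in the variables, the letters of $A$, and their inverses. The set $A$ is part of the input, and $N$ denotes $\abs A$ plus the length of $\Phi$. By $\poly(N)$ we mean a quantity bounded by a fixed polynomial in $N$.

Let $y$ be a tuple in a group $G$ containing $F(A)$. A \emph{witness} for $y$ is a tuple $x$ in $G$ for which $\phi(x,y)$ holds. If there is none, then $y$ is a \emph{counterexample} in $G$.

\subsection{Words over a graph}

Graphs are finite and connected, and each edge $e$ has an inverse edge $\ov e\neq e$. A path is \emph{reduced} if it has no factor $e\ov e$. Let $\Gamma$ be a graph with $m$ edges, where $e$ and $\ov e$ are counted separately. A \emph{sort} is a pair $(e,f)$ such that some non-empty reduced path begins with $e$ and ends with $f$. A reduced path of length greater than $m$ repeats an edge, so it can be shortened without changing its sort.

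An \emph{alphabet} over $\Gamma$ is a set with an involution $b\mapsto\ov b$ without fixed points, in which every letter $b$ has a sort $(e_b,f_b)$, and $\ov b$ has the sort $(\ov{f_b},\ov{e_b})$. The \emph{inverse} of $w=b_1\cdots b_k$ is $\ov w=\ov{b_k}\cdots\ov{b_1}$. The word $w$ is \emph{admissible} if $f_{b_i}e_{b_{i+1}}$ is a reduced path for all $i<k$. For $k\geq1$ it then has the sort $(e_{b_1},f_{b_k})$. Since $b\ov b$ is never admissible, no non-empty admissible word equals its inverse. The edges of $\Gamma$ form an alphabet whose admissible words are the reduced paths.

A \emph{substitution} sends each letter to a non-empty admissible word of the same sort and commutes with inversion. It maps admissible words to admissible words. In particular, letters can always be substituted by reduced paths of length at most $m$.

\subsection{Systems}

A \emph{system} $S$ is a finite list of equations $U=V$. The sides are words in letters, \emph{unknowns} $x$, $\ov x$, and \emph{parameters} $y_j$, $\ov{y_j}$ for $1\leq j\leq d$. It has \emph{size} $(n,\ell)$ if the number of equations plus the number of occurrences of unknowns and parameters is at most $n$, and there are at most $\ell$ occurrences of letters. The unknowns are then taken from a fixed list of length $n$.

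Let $y$ be a tuple of admissible words, possibly empty, which serve as values of the parameters. A \emph{solution} of $S$ \emph{over} $y$ gives each unknown of $S$ a non-empty value such that the two sides of each equation become the same admissible word. We call this word the \emph{value} of the equation. A solution may use letters which occur neither in $S$ nor in $y$. They can be removed by a substitution.

\begin{theorem}[Diekert, Guti\'errez, Hagenah \cite{DGH05}]\label{thm:dgh}
Solvability of systems of equations with regular constraints in a free monoid with involution is in {\rm PSPACE}. The alphabet and the automata for the constraints are part of the input.
\end{theorem}

Admissibility and sorts are regular constraints, so the theorem applies to systems without parameters.

Suppose that $\Gamma$ has a base vertex which carries a loop edge $a$ for each $a\in A$. We identify $\pi_1(\Gamma)$ with the set of reduced closed paths at the base vertex. It contains $F(A)$. The following translation is standard.

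\begin{lemma}\label{lem:translate}
There is a list $\cS$ of systems of size $(n,n)$, where $n=O(N)$ and the letters are edges of $\Gamma$, such that for every tuple $y$ in $\pi_1(\Gamma)$ the following holds.
\begin{enumerate}[1)]
\item If $y$ has a witness in $\pi_1(\Gamma)$, then some $S\in\cS$ is solvable over $y$.
\item Every solution by paths of some $S\in\cS$ over $y$ yields a witness $x$ such that, for each atom $r=1$, the element $r(x,y)$ is trivial or is the value of an unknown.
\end{enumerate}
The list can be computed in time $2^{\poly(N+m)}$.
\end{lemma}

\begin{proof}
For each atom $c_1\cdots c_k=1$ take unknowns $t_1,\dots,t_k$ for its prefixes, and put $t_0=1$. Reduced closed paths satisfy $t_i=t_{i-1}c_i$ in the group if and only if there are $p,q,s$ with
\[
 t_{i-1}=pq,\qquad c_i=\ov q s,\qquad t_i=ps
\]
as words. Write down these equations, with new unknowns $p,q,s$ each time. For every variable $x_i$ which is to be non-trivial add $x_i=ex_i'$ and $x_i=x_i''f$, where the edge $e$ begins and the edge $f$ ends at the base vertex. Finally erase the unknowns which are to be empty. An atom is declared true if its unknown $t_k$ is erased. The list consists of the results of all choices for which these truth values satisfy $\phi$.
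\end{proof}

\section{Parsing}\label{sec:parsing}

\subsection{Local rules}

A \emph{rule} of radius $r\in\{1,2\}$ is a set of words of length $2r$ which is closed under inversion. Consider a position between two letters of an admissible word $w$, with at least $r$ letters on either side. Its \emph{window} consists of the $r$ letters before it and the $r$ letters after it. The position is a \emph{cut} if its window belongs to the rule.

If $w$ has at least two cuts, then they factorize it as $w=u\,w_1\cdots w_k\,v$. We call $w_1\cdots w_k$ the \emph{core}, and
\[
 w'=[w_1]\cdots[w_k]
\]
the \emph{parse} of $w$. Here $[w_i]$ is a new letter with the sort of $w_i$ and with inverse $[\ov{w_i}]$. If $w$ has fewer than two cuts, then the core and $w'$ are empty, and we write $w=uv$, splitting at the cut if there is one. In both cases $w=u\,\theta(w')\,v$ for the substitution $\theta\colon[w_i]\mapsto w_i$. If $w$ is not empty, then $w'$ is shorter than $w$.

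Two kinds of rules are used most often.

The \emph{block rule} has radius $1$ and cuts between any two different letters. The words $u,v,w_i$ are then powers of letters, and $w'$ has no two equal adjacent letters.

For a \emph{minima rule} we order the pairs $\{b,\ov b\}$ linearly, and call one letter in each pair positive and the other negative. A \emph{local minimum} of a word is a letter which is strictly smaller than both its neighbours. The window $b_1b_2b_3b_4$ belongs to the rule if $b_3$ is a positive local minimum or $b_2$ is a negative local minimum. This condition is invariant under inversion. Each local minimum causes at most one cut, and two local minima are never adjacent.

\begin{lemma}\label{lem:phrase}
Let $w$ be an admissible word over an alphabet with $K$ letters, with no two equal adjacent letters. For a minima rule, a factor of $w$ with no cut in its interior has length at most $K+2$.
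\end{lemma}

\begin{proof}
Adjacent letters belong to different pairs. After the first and the last letter of the factor are removed, no local minimum is left. So the remaining letters first increase strictly and then decrease strictly, and there are only $K/2$ pairs.
\end{proof}

Next we describe how systems follow a parsing. Let $\theta$ be a substitution, and let $y,y'$ be tuples with $y_j=u_j\theta(y_j')v_j$. Let $S,S'$ be systems, and let words $u_x,v_x$ be given for each unknown $x$ of $S$. Replace in $S$ each $x$ by $u_x\,x\,v_x$ and each $y_j$ by $u_j\,y_j\,v_j$, and treat the inverses accordingly. Then delete the unknowns which do not occur in $S'$, and the parameters for which $y_j'$ is empty. We write
\[
 S'\vdash S
\]
if the result is, symbol by symbol, the system obtained by applying $\theta$ to the letters of $S'$, and if $u_xv_x$ is non-empty for every deleted unknown $x$.

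In this case every solution $\sigma'$ of $S'$ over $y'$ can be \emph{pulled back} to a solution of $S$ over $y$. Namely, put $\sigma(x)=u_x\,\theta(\sigma'(x))\,v_x$, where the middle factor is missing for deleted unknowns. On letters where $\theta$ is not defined we let it be the identity.

\begin{lemma}\label{lem:step}
Let $\sigma$ be a solution over $y$ of a system $S$ of size $(n,\ell)$. Parse the words $y_j$ and $\sigma(x)$ by some rule, and let $u_j,v_j,u_x,v_x$ be their outer parts. Then there is a system $S'\vdash S$ of size $(n,\ell+8n)$ which is solved over $y'$ by the non-empty parses $\sigma(x)'$. For a minima rule, $S'$ has size $(n,\ell/2+8n)$.

The values of the equations of $S'$ are obtained from those of $S$ by splitting them at all their cuts and turning each part into a letter.
\end{lemma}

\begin{proof}
Let $W$ be the value of an equation, and consider one of its sides. At each occurrence of an unknown or parameter, the cuts of its value are cuts of $W$. Inside its core $W$ has no further cuts, because the windows of these positions lie in the value. Hence the non-empty cores, and the stretches between them, are unions of parts of $W$. Keep the unknown or parameter in place of each such core, and write each stretch as the sequence of its parts, taken as letters. Both sides then evaluate to the sequence of all parts of $W$. This defines $S'$.

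Suppose that the side has $k$ occurrences of unknowns and parameters. There are at most $k+1$ stretches, and each contributes one letter more than it has interior cuts. Such a cut is of one of three kinds. It may be the only cut of a value, which happens at most $k$ times. Its window may have an end of a value in its interior, which happens at most $6k$ times. Or its window lies in a run of letters of $S$. A run of length $l$ contains at most $l$ such cuts, and at most $l/2$ for a minima rule. The bounds follow by summing over all sides.
\end{proof}

Thus the block rule followed by a minima rule changes the size as follows:
\begin{equation}\label{eq:sizes}
 (n,24n)\ \longrightarrow\ (n,32n)\ \longrightarrow\ (n,24n).
\end{equation}

\subsection{Programs for solutions}

A \emph{program} is a finite sequence of non-empty admissible words. Each of them is one of some given \emph{terminals}, or the inverse of an earlier word, or the product of two earlier words, or a positive power of an earlier word. The \emph{length} of the program is the number of its words; exponents are not counted. It \emph{computes} a solution if it contains all values of the unknowns.

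\begin{lemma}\label{lem:program}
Let $S$ be a solvable system of size $(n,24n)$ without parameters, over a graph $\Gamma$ with $m$ edges. Then some solution is computed by a program of length $2^{\poly(n+m)}$ whose terminals are letters of $S$ and edges of $\Gamma$.
\end{lemma}

\begin{proof}
Start with any solution and perform the following round. First replace the letters which do not occur in $S$, up to inversion, by representatives of their sorts. Then $O(n+m^2)$ letters are in use. Apply Lemma~\ref{lem:step} with the block rule to get $S_1\vdash S$. In the solution of $S_1$ replace by $[b]$ each letter $[b^k]$ which does not occur in $S_1$, up to inversion. Again we have a solution with $O(n+m^2)$ letters, and the values of the equations have no equal adjacent letters. Apply Lemma~\ref{lem:step} with a minima rule to get $S_2\vdash S_1$.

By \eqref{eq:sizes}, the system $S_2$ has size $(n,24n)$. By Lemma~\ref{lem:phrase}, its letters and the words $u_x,v_x$ of the second step are products of $O(n+m^2)$ letters of the intermediate level. These letters, and the words $u_x,v_x$ of the first step, are powers of letters of the original level. There, a letter which does not occur in $S$ may be replaced by a path of length at most $m$. Hence a program as in the lemma for any solution of $S_2$ pulls back to such a program for a solution of $S$, and the length increases by at most $\poly(n+m)$.

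Each round shortens the values of the unknowns, so after finitely many rounds no unknown is left. Up to a renaming of letters which respects sorts and inversion, there are $2^{\poly(n+m)}$ systems of size $(n,24n)$. If a system appears twice, we omit the rounds in between. Pulling back through the remaining rounds gives the program.
\end{proof}

\section{Narrow counterexamples}\label{sec:narrow}

\begin{definition}\label{def:narrow}
A tuple $y$ of admissible words is \emph{$(w,R)$-narrow} if there are at most $w$ admissible words, each with a marked factor of length at most $R$, such that the following holds. Every non-empty factor of every $y_j$ has, up to inversion, an occurrence in one of these words which shares a letter position with the marked factor.
\end{definition}

A $(w,R)$-narrow tuple involves at most $2wR$ letters, inverses included, but it can be arbitrarily long. In this section we prove:

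\begin{theorem}\label{thm:narrow}
There is a bound $w=2^{\poly(N)}$ such that the following assertions are equivalent:
\begin{enumerate}[i.)]
\item The sentence $\Phi$ is false in $F(A)$.
\item There is a $(w,1)$-narrow counterexample in $F(A\cup Z)$ for some set $Z$ of at most $d$ new generators.
\item There is a counterexample in $F(A\cup Z)$ for some finite set $Z$.
\end{enumerate}
\end{theorem}

Here elements of $F(A\cup Z)$ are written as reduced words, that is, as reduced paths in the graph with one vertex and the loops $A\cup Z$.

\subsection{Labelled graphs and lines}

A \emph{labelled graph} is a graph $\Gamma$ whose edges are labelled by letters of $A^{\pm1}$, inverse edges having inverse labels. We require that it has a base vertex with a distinguished loop labelled $a$ for each $a\in A$, and that every other vertex has two outgoing edges with different labels. Reading labels defines a homomorphism
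\[
 \eta\colon\pi_1(\Gamma)\to F(A)
\]
which is the identity on $F(A)$. A path is \emph{legal} if its label is a reduced word. Legal paths are reduced.

A vertex is \emph{essential} if its valence is at least $3$; this includes the base vertex. An \emph{arc} is a non-empty reduced path whose endpoints are essential and whose interior vertices are not. Arcs are legal. They are the edges of a graph $\Gamma^0$ with the same fundamental group as $\Gamma$. If this group has rank $\rho$, then there are at most $6\rho$ arcs.

A \emph{line} is a pair $(P,Q)$ of paths such that $PQ$ is a path. A path \emph{crosses} the line if it, or its inverse, consists of a non-empty suffix of $P$ followed by a non-empty prefix of $Q$. A set $\cL$ of lines \emph{covers} a reduced path $W$ if every subpath of $W$ with an essential interior vertex crosses some line of $\cL$.

Subpaths and inverses of covered paths are covered, and arcs are always covered. If $W_1,W_2$ are covered and $W_1W_2$ is reduced, then $W_1W_2$ is covered after the line $(W_1,W_2)$ is added. Similarly, a reduced power $W^k$ of a covered path is covered after $(W^k,W^k)$ is added.

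Let $\alpha,\beta$ be legal paths with the same initial vertex and the same label. To \emph{zip} them means to identify the $i$-th edge of $\alpha$ with the $i$-th edge of $\beta$ for all $i$. This is a sequence of Stallings folds \cite{Sta83}. The quotient $\Gamma'$ is a labelled graph, the map $\pi_1(\Gamma)\to\pi_1(\Gamma')$ is onto, and legal paths remain legal. Although a zip may consist of very many folds, it costs only three lines.

\begin{lemma}\label{lem:zip}
Suppose that $\cL$ covers $\alpha$ and $\beta$. Then there is a set of at most $\abs{\cL}+3$ lines in $\Gamma'$ which covers the image of every legal path covered by $\cL$.
\end{lemma}

\begin{proof}
Call a vertex of $\Gamma$ \emph{special} if it is essential or an endpoint of $\alpha$ or $\beta$. For each of the at most three special vertices which are not essential, take an arc through it, split at that vertex, as a new line. We claim that the images of the old and the new lines suffice.

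Let $W$ be legal and covered by $\cL$. Let $U$ be a subpath of $W$ with an interior vertex $v$ whose image is essential in $\Gamma'$. Call two vertices \emph{partners} if they are the $i$-th vertices of $\alpha$ and $\beta$ for some $i$. If two partners are not special, then the two edges at one of them are identified with the two edges at the other. So a class of identified vertices without a special member becomes a vertex of valence $2$. Hence there is a chain $v=v_0,\dots,v_k$ of successive partners in which $v_k$ is special.

Put $U_0=U$. Suppose that $U_j$ has the interior vertex $v_j$, but no special interior vertex. Say that $v_j$ is the $i$-th vertex of $\alpha$, and $v_{j+1}$ is that of $\beta$. The interior vertices of $U_j$ have valence $2$, and none is an endpoint of $\alpha$. Therefore $U_j$ is, up to inversion, a subpath of $\alpha$ around its $i$-th vertex. Let $U_{j+1}$ be the corresponding subpath of $\beta$. It has the same image as $U_j$, and $v_{j+1}$ is one of its interior vertices.

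In this way we reach a path $U_j$ with a special interior vertex. Up to inversion it is a subpath of $W$, $\alpha$, or $\beta$. If it has an essential interior vertex, then it crosses a line of $\cL$. Otherwise it lies in an arc and crosses one of the new lines.
\end{proof}

\begin{lemma}\label{lem:foldprogram}
Consider a program of length $k$ whose words are paths in $\Gamma$, and whose terminals are legal and covered by $\cL$. Then a sequence of zips leads to a labelled graph $\Gamma'$ with the following properties.
\begin{enumerate}[1)]
\item The image of each word of the program is homotopic, relative to its endpoints, to a legal path.
\item Some set of at most $\abs\cL+6k$ lines covers the images of all legal paths covered by $\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
We go through the program and keep a legal covered representative for each word treated so far. By Lemma~\ref{lem:zip} these properties survive later zips. Terminals and inverses need no work.

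For a product of two words with representatives $P,Q$, zip the longest prefixes of $\ov P$ and $Q$ which have the same label. After the two prefixes are cancelled, the rest of $PQ$ is legal. One more line covers it.

For a power with exponent $h\geq2$, the representative $P$ is closed, and we may assume that it is not empty. Write its label as $cuc^{-1}$ with $u$ cyclically reduced. Zip the prefixes of $P$ and $\ov P$ with label $c$. Now $P=CU\ov C$ with a closed path $U$, and $CU^h\ov C$ is a legal representative of the power. Three more lines cover it.
\end{proof}

\subsection{Folding along a witness}

Let $\Gamma$ be a labelled graph of rank at most $N$, and let $Y$ be a $d$-tuple of legal closed paths at the base vertex, covered by $\cL$. We consider words and systems over the graph $\Gamma^0$. Its number of edges is $m\leq 6N$.

\begin{lemma}\label{lem:shortest}
Let $S$ be a system of size $(n,n)$ whose letters are arcs. Let $\sigma$ be a solution by paths over $Y$ for which the total number of arcs is minimal. Then $\cL$ and at most $2n+m^{m+2}$ further lines cover the values of all equations.
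\end{lemma}

\begin{proof}
For each junction between two symbols in a side of an equation, add the line given by the values of the parts before and after the junction. Add also all lines $(P,Q)$ such that $P,Q$ are products of arcs and $PQ$ is reduced with at most $m$ arcs.

Extend a subpath with an essential interior vertex minimally to a product $U$ of arcs. This creates no new essential interior vertices. So it is enough to show that if $U$ has more than $m$ arcs, then it crosses a junction line or occurs, up to inversion, in some $Y_j$. Suppose that neither holds. Then every occurrence of $U$ or $\ov U$ in the value of an equation lies, on both sides, inside the value of a single occurrence of an unknown.

Consider oriented occurrences of $U$ in the words $\sigma(x)$. A \emph{move} reads such an occurrence at a place where $x$ or $\ov x$ appears in an equation, and passes to the same positions on the other side. Let $\cO$ be an orbit under moves. We claim that distinct members $I,J$ of $\cO$ have no arc position in common.

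Suppose they have. If their orientations are opposite, then their intersection is a non-empty reduced path equal to its inverse, which is impossible. So $J$ is a translate of $I$ by some $\delta\neq0$. Since they overlap, each move of $I$ applies to $J$ as well and takes both into the same unknown, in the same relative position. Thus a sequence of moves from $I$ to $J$ takes $J$ to the translate of $I$ by $2\delta$. Repeating this gives infinitely many translates, a contradiction.

Now replace every member of $\cO$ by a fixed shorter reduced path of the same sort as $U$. The members of $\cO$ occupy the same positions on the two sides of each equation. So we obtain a shorter solution, contrary to the choice of $\sigma$.
\end{proof}

The next proposition is the central step. A witness may have very many illegal turns, and we cannot afford a zip for each of them. We therefore treat its maximal legal subpaths as letters and solve the equations again.

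\begin{proposition}\label{prop:round}
Suppose that $Y$ has a witness in $\pi_1(\Gamma)$, but $\eta(Y)$ is a counterexample in $F(A)$. Then a sequence of zips leads to a labelled graph of smaller rank in which the image of $Y$ is covered by $\abs\cL+2^{\poly(N)}$ lines.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:translate} for $\Gamma^0$, some system $S\in\cS$ is solvable over $Y$. Take a shortest solution by paths. By Lemma~\ref{lem:shortest}, the values of its equations are covered after $2^{\poly(N)}$ lines are added to $\cL$.

Apply Lemma~\ref{lem:step} with the rule of radius $1$ which cuts between two arcs exactly when their product is not legal. The paths $Y_j$ have no cuts. So we obtain a solvable system $S'\vdash S$ of size $(n,9n)$ \emph{without parameters}. Its letters stand for legal subpaths of the values of the equations of $S$. The words $u_x,v_x$ are such subpaths, too. All these paths are therefore legal and covered.

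By Lemma~\ref{lem:program}, some solution of $S'$ is computed by a program of length $2^{\poly(N)}$ from letters of $S'$ and arcs. Pull it back. We obtain a solution of $S$ by paths over $Y$, computed by a program of length $2^{\poly(N)}$ whose terminals are legal and covered.

Let $x$ be the witness which this solution yields according to Lemma~\ref{lem:translate}. Since $\eta(x)$ is not a witness for $\eta(Y)$, some atom $r=1$ changes its truth value under $\eta$. Thus the element $t=r(x,Y)$ satisfies $t\neq1$ and $\eta(t)=1$. By Lemma~\ref{lem:translate} it is a word of the program.

Apply Lemma~\ref{lem:foldprogram}. In $\Gamma'$ the image of $t$ is homotopic to a legal path whose label represents $1$, hence to the empty path. So the epimorphism $\pi_1(\Gamma)\to\pi_1(\Gamma')$ is not injective. Free groups of finite rank are Hopfian, and therefore the rank has dropped.
\end{proof}

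\begin{proof}[Proof of i.) $\Rightarrow$ ii.) in Theorem~\ref{thm:narrow}]
Let $y$ be a counterexample in $F(A)$. Take one vertex with the loops $A$, and attach to it, for each $j$, a new closed path $Y_j$ whose label is the reduced word $y_j$. This labelled graph has rank at most $\abs A+d\leq N$. The empty set of lines covers $Y$.

Apply Proposition~\ref{prop:round} as long as $Y$ has a witness. The label of $Y$ remains $y$, and the rank never falls below $\abs A$. After at most $d$ rounds we have a labelled graph $\Gamma$ such that $Y$ is a counterexample in $\pi_1(\Gamma)$ and is covered by $2^{\poly(N)}$ lines.

Choose a spanning tree of $\Gamma^0$. The arcs outside the tree give a basis $A\cup Z$ of $\pi_1(\Gamma)$ with $\abs Z\leq d$. Deleting the tree arcs from $Y_j$ gives its reduced word $\tilde y_j$ in this basis.

Only reduced paths have to cross lines, so we may shorten or discard lines until $PQ$ is reduced for each line $(P,Q)$. Write down the arcs outside the tree which $PQ$ traverses completely. They form a reduced word. Mark the last of its letters which begins within $P$, if there is one.

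A factor of $\tilde y_j$ of length at least $2$ comes from a subpath of $Y_j$ which runs from the beginning of its first arc to the end of its last arc. This subpath has an essential interior vertex, so it crosses a line. In the word of that line we get an occurrence of the factor, up to inversion, which contains the marked letter. For factors of length $1$ we add the letters of $A\cup Z$ as marked words. Thus $\tilde y$ is $(2^{\poly(N)},1)$-narrow.
\end{proof}

\begin{example}
The sentence $\forall y\,\exists x\,(ya\neq ay\ \vee\ y=x^2)$ has the counterexample $a^k$ for every odd $k\geq 3$. At the start $Y$ is a new generator, and it has a witness because it does not commute with $a$. The commutator of $Y$ and $a$ lies in the kernel of $\eta$. Folding along it wraps $Y$ around the loop $a$. We end with the counterexample $a^k$, which is $(1,1)$-narrow however large $k$ is.
\end{example}

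\subsection{Removing the new generators}

The implication ii.) $\Rightarrow$ iii.) is trivial. The remaining implication iii.) $\Rightarrow$ i.) is known; the method goes back to Merzlyakov \cite{Mer66} and Sacerdote \cite{Sac73}. We include a proof because it gives a bound on lengths.

\begin{lemma}\label{lem:merz}
If there is a counterexample $y$ in $F(A\cup Z)$ with $\abs{y_j}\leq L$ for all $j$, where $L\geq 1$, then there is a counterexample in $F(A)$ of length at most $\poly(N+\abs Z)\,L^2$.
\end{lemma}

\begin{proof}
Fix different letters $a,b\in A$. Define a retraction $\psi\colon F(A\cup Z)\to F(A)$ by
\[
 \psi(z)=a\,b^{k_{z,0}}\,a\,b^{k_{z,1}}\cdots a\,b^{k_{z,3N+2}}\,a\qquad(z\in Z).
\]
The \emph{outer} exponents $k_{z,0}$ and $k_{z,3N+2}$ are the $2\abs Z$ different positive multiples of $L+1$ up to $K=2\abs Z(L+1)$. The other, \emph{inner} exponents are the first integers greater than $2K+L$, all different. We show that $\psi(y)$ is a counterexample.

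Reduce $\psi(y_j)$ freely. An outer power of $b$ may merge with a power $b^i$, $\abs i\leq L$, and with a neighbouring outer power. The resulting exponent could vanish only if $y_j$ had a factor $zz^{-1}$ or $z^{-1}z$. Hence all inner powers survive as maximal powers of $b$, and every other maximal power of $b$ has an exponent of absolute value at most $2K+L$.

Suppose that $\psi(y)$ has a witness $x$. Evaluate all atoms at $(x,\psi(y))$ letter by letter, using at most $N$ multiplications. Consider normal forms in the free product $\langle b\rangle * F(A\setminus\{b\})$. In a multiplication some syllables cancel completely, and then at most one pair of syllables merges. So at most $3N$ syllables are inputs or results of a merge. For each $z$ choose one of its $3N+1$ inner exponents, say $k_z$, such that $b^{\pm k_z}$ is not among these syllables. Write $\psi(z)=s_z\,b^{k_z}\,t_z$.

For $g\in F(A)$ let $\lambda(g)\in F(A\cup Z)$ be obtained from the normal form of $g$ by replacing each syllable $b^{\pm k_z}$ by $(s_z^{-1}z\,t_z^{-1})^{\pm1}$. The map $\lambda$ fixes the letters of $A$, commutes with inversion, and respects the multiplications considered above. Moreover $\lambda(\psi(y_j))=y_j$. Hence
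\[
 r(\lambda(x),y)=\lambda\bigl(r(x,\psi(y))\bigr)
\]
for every atom $r=1$. Since $\psi\lambda$ is the identity, $\lambda(g)=1$ holds only for $g=1$. So all atoms keep their truth values, and $\lambda(x)$ is a witness for $y$. This is a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:narrow}.

\begin{remark}
The $\forall\exists$-theory of a free monoid of rank $2$ is undecidable \cite{Dur95}. Lemma~\ref{lem:merz} has no counterpart there: the sentence saying that each non-empty word begins with $a$ or $b$ becomes false when a generator is added.
\end{remark}

\section{Deciding $\forall\exists$-sentences}\label{sec:decide}

Fix $Z$ with $\abs Z\leq d$. From now on $\Gamma$ is the graph with one vertex and the loops $A\cup Z$. Let $\cS$ and $n$ be as in Lemma~\ref{lem:translate}, and let $w$ be as in Theorem~\ref{thm:narrow}. Fix an alphabet $C$ of size $2^{\poly(N)}$ which contains the edges of $\Gamma$ and has at least $24w+64n$ letters of each sort.

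\subsection{Parsing narrow tuples}

\begin{lemma}\label{lem:history}
Let $y^{(0)}$ be $(w,1)$-narrow. Let $y^{(t+1)}$ be the parse of $y^{(t)}$ by the block rule if $t$ is even, and by any minima rule if $t$ is odd. Then each $y^{(t)}$ involves at most $24w$ letters, inverses included, and all $y^{(t)}_j$ are empty for large $t$.
\end{lemma}

\begin{proof}
Let $y$ be $(w,R)$-narrow, and parse it by a rule of radius $r$. Parse the $w$ words of Definition~\ref{def:narrow} as well; if necessary, extend the order to their letters. Enlarge each marked factor by $r$ letters on both sides, as far as possible. In the parse, mark the letters which come from parts meeting the enlarged factor.

Let $f'$ be a non-empty factor of $y_j'$. The factor $f=\theta(f')$ of $y_j$ lies between two cuts, so it extends by $r$ letters on both sides. Up to inversion, this extension occurs in one of the $w$ words and meets the marked factor. That occurrence of $f$ has the same cuts as in $y_j$, at its ends and in its interior, and it meets the enlarged factor. So $f'$ occurs in the parse and meets the new marked factor.

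The new marked factor has length at most $R+2$ for the block rule, and at most $1+\lceil(R+4)/2\rceil$ for a minima rule. By induction $y^{(t)}$ is $(w,10)$-narrow for even $t$ and $(w,12)$-narrow for odd $t$. The last assertion holds because parsing shortens non-empty words.
\end{proof}

After renaming letters, we may therefore assume that all $y^{(t)}$ are tuples over $C$. The algorithm will build them in the reverse order, beginning with the tuple of empty words.

\subsection{Profiles}

A \emph{step} consists of a rule, a subalphabet $B\subseteq C$ with $\abs B\leq24w$, an injective substitution $\theta$ from $B$ to words over $C$, and words $u_j,v_j$ over $C$ for $1\leq j\leq d$. There are two kinds of steps.
\begin{itemize}
\item In a \emph{block step} the rule is the block rule, and all words $\theta(b),u_j,v_j$ are powers of letters. We put $(\ell,\ell')=(24n,32n)$.
\item In a \emph{minima step} the rule is a minima rule on $C$, and these words have length at most $\abs C+2$. We put $(\ell,\ell')=(32n,24n)$.
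\end{itemize}
The step turns a tuple $y'$ over $B$ into the tuple $y$ with $y_j=u_j\theta(y_j')v_j$. It is \emph{valid} for $y'$ if each $y_j$ is admissible and parsing it gives back this factorization, the letter $[\theta(b)]$ being identified with $b$. By Lemmas~\ref{lem:phrase} and~\ref{lem:history}, each passage from $y^{(t+1)}$ to $y^{(t)}$ is a valid step.

The \emph{local data} of $y$ record, for each $j$, the factors of length at most $4$ of $\triangleright\, y_j\,\triangleleft$, where $\triangleright$ and $\triangleleft$ are end markers. Every such factor, and hence every window, lies in the image of a factor of length at most $4$ of $\triangleright\, y_j'\,\triangleleft$. Here $\triangleright$ is mapped to $\triangleright\, u_j$, and $\triangleleft$ to $v_j\,\triangleleft$. So the step and the local data of $y'$ determine whether the step is valid, and they determine the local data of $y$.

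\begin{definition}
The \emph{profile} $\cP_\ell(y)$ of a tuple $y$ over $C$ is the set of all systems of size $(n,\ell)$ with letters in $C$ which are solvable over $y$.
\end{definition}

For $\ell\leq32n$ there are $(\abs C+n+d)^{O(n)}=2^{\poly(N)}$ systems of this size. So a profile can be stored in exponential space.

Given a step, we say that $S'$ \emph{leads to} $S$ if $S'\vdash S$ holds for some extension of $\theta$ to the letters of $S'$ outside $B$ and some words $u_x,v_x$, all with values over $C$. For a block step we require in addition that these values are powers of letters. This relation depends on $y'$ only through the information which $y_j'$ are empty.

\begin{lemma}\label{lem:profile}
If a step is valid for $y'$ and turns it into $y$, then a system $S$ of size $(n,\ell)$ over $C$ belongs to $\cP_\ell(y)$ if and only if some $S'\in\cP_{\ell'}(y')$ leads to $S$.
\end{lemma}

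\begin{proof}
If $S'$ leads to $S$, then solutions over $y'$ pull back to solutions over $y$.

Conversely, take a solution of $S$ over $y$, and extend the rule to its letters. The parse of $y$ is $y'$, because the step is valid. Lemma~\ref{lem:step} and \eqref{eq:sizes} give a system $S'\vdash S$ of size $(n,\ell')$ which is solvable over $y'$. At most $64n$ of its letters, inverses included, lie outside $B$. We rename them into $C\setminus B$, so that $S'\in\cP_{\ell'}(y')$.

For a block step, their images under $\theta$ and the words $u_x,v_x$ are powers of letters. If these words use letters outside $C$, we replace those by letters of $C$ of the same sorts. This preserves $S'\vdash S$.
\end{proof}

For a minima step, ``$S'$ leads to $S$'' can be decided in exponential space. Indeed, the remaining unknowns and parameters must appear in the same order in corresponding sides, and the stretches between them must be equal. This is a system of word equations with regular constraints, of size $2^{\poly(N)}$, for the missing values of $\theta$ and the words $u_x,v_x$. So Theorem~\ref{thm:dgh} applies.

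A block step has unbounded exponents. Let $k$ be the vector of the exponents of the words $\theta(b),u_j,v_j$. It has $2^{\poly(N)}$ entries.

\begin{lemma}\label{lem:exponents}
For every block step there is another one, whose exponents have $2^{\poly(N)}$ binary digits, which is valid for the same local data, produces the same local data, and has the same relation ``leads to''. For such a step this relation can be decided in exponential space.
\end{lemma}

\begin{proof}
Let $q\geq 3$ be a sufficiently large polynomial in $n$. Call two exponent vectors \emph{similar} if they are congruent modulo $(2^q)!$ and give the same sign to every affine form which has at most $q$ non-zero coefficients, all of them integers of absolute value at most $2^q$. The constant term counts as a coefficient.

A similarity class is defined by a system of linear equations, inequalities, and congruences of binary length $2^{\poly(N)}$. A solvable integer program has a solution whose binary length is polynomial in that of the program \cite{GS78}. So $k$ is similar to a vector with $2^{\poly(N)}$ binary digits. Replace $k$ by this vector and keep all letters. Injectivity of $\theta$, validity, and the local data depend only on which entries of $k$ are equal to each other or to one of $0,\dots,4$. They are not affected.

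Now fix $S$ and $S'$. The equality required for $S'\vdash S$ involves $O(n)$ powers of letters. Choose the letters in the missing values of $\theta$ and in $u_x,v_x$, and choose which of their exponents are $0$, $1$, or larger. Then the equality says that corresponding maximal runs of one letter have the same length. Hence $S'$ leads to $S$ if and only if one of $2^{\poly(N)}$ conditions
\begin{equation}\label{eq:ip}
 \exists z\in\N^p:\quad Mz=c(k)
\end{equation}
holds. The integer matrix $M$ has $O(n)$ rows and columns and entries of absolute value $O(n)$. The components of $c(k)$ are affine forms with coefficients of absolute value $O(n)$, which together involve $O(n)$ entries of $k$.

Let $\Delta=2^{\poly(n)}$ bound the absolute values of the minors of $M$. If \eqref{eq:ip} is solvable, then it has a solution for which the columns with $z_i>\Delta$ are linearly independent. For if they are dependent, Cramer's rule gives an integer vector in the kernel of $M$ which is supported on these columns and has entries of absolute value at most $\Delta$, one of them positive. Subtracting it repeatedly makes one more coordinate at most $\Delta$ and keeps $z$ non-negative.

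Fix the independent columns and the values of the other coordinates. By Cramer's rule, solvability now means that certain affine forms in $k$ vanish, and that certain others are non-negative and divisible by a minor of $M$. These forms involve $O(n)$ entries of $k$ and have coefficients bounded by $2^{\poly(n)}$. So \eqref{eq:ip} depends only on the similarity class of $k$. Trying all choices decides it in exponential space.
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{thm:main}
The following problem is in {\rm EXPSPACE}: given a finite set $A$ with $\abs A\geq2$ and a $\forall\exists$-sentence $\Phi$ with constants in $F(A)$, decide whether $\Phi$ holds in $F(A)$. If $\Phi$ is false, then it has a counterexample in $F(A)$ of length at most
\[
 2^{2^{2^{\poly(N)}}}.
\]
\end{theorem}

\begin{proof}
We describe a non-deterministic algorithm which accepts the false sentences. It builds a tuple $y$, but stores only its local data and its profile.
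\begin{enumerate}[1.)]
\item Guess $Z$ with $\abs Z\leq d$. Let $y$ be the tuple of empty words, and compute $\cP_{24n}(y)$ by Theorem~\ref{thm:dgh}.
\item If all letters of $y$ are edges of $\Gamma$ and $\cP_{24n}(y)$ contains no system from $\cS$, then accept.
\item Guess a minima step, and then a block step whose exponents obey the bound of Lemma~\ref{lem:exponents}. For each in turn check that it is valid, and update the local data and the profile by Lemma~\ref{lem:profile}. Return to 2.).
\end{enumerate}
All of this takes space $2^{\poly(N)}$.

By Lemma~\ref{lem:profile} the stored profile is always that of the tuple built so far. If the algorithm accepts, then this tuple is a counterexample in $F(A\cup Z)$ by Lemma~\ref{lem:translate}. Hence $\Phi$ is false in $F(A)$ by Theorem~\ref{thm:narrow}.

Conversely, let $\Phi$ be false. Theorem~\ref{thm:narrow} gives a $(w,1)$-narrow counterexample $y^{(0)}$ for some $Z$. Form $y^{(1)},\dots,y^{(T)}$ as in Lemma~\ref{lem:history}, where $T$ is even and $y^{(T)}$ consists of empty words. Let the algorithm guess the steps from $y^{(T)}$ down to $y^{(0)}$, with each block step replaced according to Lemma~\ref{lem:exponents}. This may change the tuples. By induction, however, their local data and profiles remain those of the tuples $y^{(t)}$. So the algorithm accepts.

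By Savitch's theorem the computation can be made deterministic in exponential space. Finally, the stored data can take only doubly exponentially many values. So a shortest accepting run has at most that many steps, and each step multiplies $1+\max_j\abs{y_j}$ by an at most doubly exponential factor. The bound on the length follows from Lemma~\ref{lem:merz}.
\end{proof}

\begin{corollary}\label{cor:boolean}
Boolean combinations of $\forall\exists$-sentences, in particular $\exists\forall$-sentences, are decidable over $F(A)$ in exponential space.
\end{corollary}

\section{The full first-order theory}\label{sec:full}

Since every formula is equivalent to a Boolean combination of $\forall\exists$-formulas, one may hope that Corollary~\ref{cor:boolean} extends to all sentences. It does not. This follows by combining two known theorems; we have not seen the consequence stated.

A \emph{pairing function} on an infinite set $X$ is an injective map $X\times X\to X$. Ferrante and Rackoff \cite[Chapter~8]{FR79} proved that the first-order theory of any non-empty class of pairing functions is not elementary recursive.

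Lee \cite{Lee02}, strengthening a result of Ivanov \cite{Iva98}, constructed for each $k\geq2$ a word $v_k$ in $k$ variables with the following two properties in free groups. First, $v_k(g_1,\dots,g_k)=1$ holds only if $\langle g_1,\dots,g_k\rangle$ is cyclic. Second, if $v_k(g_1,\dots,g_k)=v_k(h_1,\dots,h_k)\neq1$, then there is an element $s$ with $h_i=sg_is^{-1}$ for all $i$.

\begin{theorem}\label{thm:lower}
The first-order theory of $F(A)$, even without constants, is not elementary recursive.
\end{theorem}

\begin{proof}
For non-commuting $a,b\in F(A)$ put $p_{a,b}(x,y)=v_4(a,b,x,y)$. This element is never trivial. If $p_{a,b}(x,y)=p_{a,b}(x',y')$, then some $s$ commutes with $a$ and $b$ and conjugates $(x,y)$ to $(x',y')$. Only $s=1$ commutes with both $a$ and $b$, so $p_{a,b}$ is a pairing function.

Let $\Psi$ be a sentence about the graph of a pairing function. Obtain $\Psi_{a,b}$ by writing the equation $v_4(a,b,x,y)=z$ for each atom $p(x,y)=z$. Then $\Psi$ holds for all the functions $p_{a,b}$ if and only if
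\[
 F(A)\models\forall a\,\forall b\ (ab\neq ba\ \rightarrow\ \Psi_{a,b}).
\]
This is a polynomial time reduction, and the theorem of Ferrante and Rackoff applies.
\end{proof}

Together with Corollary~\ref{cor:boolean}, this shows where the cost of Tarski's problem lies.

\begin{corollary}
No algorithm of elementary running time transforms every sentence into a Boolean combination of $\forall\exists$-sentences which is equivalent to it over $F(A)$.
\end{corollary}

\begin{remark}
The $\forall\exists$-theory is $\Pi_2^p$-hard, because a Boolean variable can be represented by the atom $y=1$. We leave open where it lies between $\Pi_2^p$ and {\rm EXPSPACE}. It is also open whether the full theory is primitive recursive. Our argument does not extend to more alternations as it stands: Proposition~\ref{prop:round} uses that a witness can be spoiled by $\eta$ only through an element of the kernel.
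\end{remark}

\end{document}
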